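\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defi}[lemma]{Definition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{rem}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\Zh}{\widehat{Z}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\LT}{L\mathcal{T}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{[\![#1]\!]}
\newcommand{\dr}{\mathrm{d}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Stability of large dispersive solutions of the EV-system]{Asymptotic stability of large dispersive solutions of the Einstein-Vlasov system with arbitrary particle masses}
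\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study asymptotically flat solutions of the Einstein-Vlasov system without symmetry and without smallness, for any mixture of massive and massless particles. We prove that a solution whose metric settles down to the Minkowski metric at some polynomial rate, however slow, in fact decays at the rate of the linearized theory up to an arbitrarily small loss, and is globally nonlinearly stable. Dispersing data therefore form an open set. No compact support is required, and the only moment used in the momentum variable is the energy. As special cases, we obtain the stability of Minkowski space uniformly in the particle masses, and open sets of past complete spacetimes which contain trapped surfaces. The proof combines a sharp estimate for velocity averages on slowly decaying metrics with a top order energy estimate in a frame boosted along the light cone.
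\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Stability beyond small data}
Minkowski space is a stable solution of the vacuum equations, by the theorem of Christodoulou and Klainerman \cite{CK}. A proof in wave coordinates was given by Lindblad and Rodnianski \cite{LR}. For collisionless matter, stability was first shown in spherical symmetry \cite{RR,D}. Without symmetry, it is due to Fajman, Joudioux and Smulevici \cite{FJS2}, Lindblad and Taylor \cite{LT} and Wang \cite{W} for massive particles. For massless particles it is due to Taylor \cite{T} and, without compact support, to Bigorgne, Fajman, Joudioux, Smulevici and Thaller \cite{BFJST}.

Smallness cannot simply be dropped from these theorems. There are static solutions, also for massless particles \cite{AFT}, and there are solutions which collapse \cite{A}. One expects instead that the space of data contains an open region of dispersion which reaches far into the strong field regime. In spherical symmetry, large future complete solutions are known \cite{AKR,FS}. Without symmetry, the large data theory we know of is semi-global \cite{AMY}, and to our knowledge no large asymptotically flat solution with Vlasov matter was known to be stable.

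The closest result is due to Luk and Oh \cite{LO} and concerns the Einstein-scalar field system. They prove the stability of large solutions under decay assumptions which include $|g-\eta|\lesssim t^{-1}\log t$. Two questions remain. Does such a theorem hold for kinetic matter, whose trajectories are sensitive to the slow decay of the metric? And must the sharp rate be assumed, or could a solution approach flat space more slowly and be unstable?

\subsection{The Einstein-Vlasov system with arbitrary masses}
We consider countably many species of particles with rest masses $m_j\ge0$. The species $j$ is described by a function $f_j\geq 0$ on the future co-mass shell $\{g^{-1}(p,p)=-m_j^2\}$, and the equations are
\begin{equation}\label{EV}
\Ric(g)-\tfrac12 R\,g=T:=\sum_j\int f_j\,p\otimes p\;\dr\mu_j,\qquad \T f_j=0 .
\end{equation}
Here $\dr\mu_j$ is the induced measure on the fibres and $\T$ generates the geodesic flow.

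\subsection{The main result}
We answer both questions. A precise formulation is Theorem \ref{main}.

\begin{theorem}[Main theorem, rough version]
Consider a smooth asymptotically flat solution of \eqref{EV}, of any size. Assume that its metric has the usual radiative fall-off along outgoing light cones, and that it converges to the Minkowski metric at timelike infinity like $t^{-\sigma}$ for some $\sigma>0$. Then, in suitable coordinates, it converges like $t^{-1+\delta}$ for every $\delta>0$. Moreover, all nearby initial data have future causally geodesically complete developments which decay at this rate.
\end{theorem}

The nearby data need have no symmetry, and their particle masses may differ from those of the given solution. In particular a massless solution remains dispersive when its particles are given a small mass.

\subsection{Technical aspects}

\subsubsection{Velocity averages on a slowly decaying metric}
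If the metric decays like $t^{-\sigma}$, a massive particle drifts from its free trajectory by $t^{1-\sigma}$. Each commutation with the complete lifts of \cite{FJS1} then loses a power of $t$. We show that the velocity averages nevertheless obey the flat estimates, with all their derivatives and uniformly in the mass. As in \cite{BD,LT}, the proof uses changes of variables along characteristics. The observation that makes it uniform is that a species of mass $m$ and energy of order one spreads over a layer of thickness $1+m^2t$ behind the light cone. On this scale its flow is close to the free one.

\subsubsection{The top order estimates}
In \cite{BFJST}, the top order Vlasov energy grows and the estimates close through a hierarchy between the null components of the metric. With large data there is no small constant in front of the borderline terms. We measure all tensors in a frame which is boosted along the light cone. In this frame the coupling between the two fields is bounded and all other terms decay. High derivatives then grow at most like a power of $t$ whose exponent does not depend on their order, and interpolation makes this growth harmless. Energy estimates with large weights in a comparable geometry at null infinity appear in the work of Hintz and Vasy \cite{HV1,HV2}. The weights which count homogeneous vector fields follow \cite{BFJST}.

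\subsubsection{The gauge}
As in \cite{LO}, we take the gauge source from the background solution, write the mass term in a form which leaves the outgoing light cones in place, and obtain smallness from large distances. At low order we use the weak null structure and the gauge condition in the manner of \cite{LR}.

\section{Strategy of the proof and outline of the paper}

\subsection{The initial data}
We work on $\M=[0,\infty)\times\R^3$, with the Minkowski metric $\eta$ and its connection $\nabla$. Let
$$r=|x|,\quad \omega=\frac xr,\quad u=t-r,\quad u_\pm=\max(\pm u,0),\quad \rho=\jp{t+r},$$
where $\jp z=(1+|z|^2)^{1/2}$. The null frame is $L=\partial_t+\partial_r$, $\Lb=\partial_t-\partial_r$, $e_1,e_2$, where $(e_A)$ is a local orthonormal frame of the spheres which depends only on $\omega$. We write $h_{\LT}$ for the components $h_{LL}$ and $h_{LA}$. We fix $0<\gamma<\frac12$, and a smooth function $\chi$ which vanishes on $(-\infty,\frac14]$ and equals $1$ on $[\frac12,\infty)$.

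\subsubsection{The matter}
On a mass shell we use the coordinates $(t,x,p_1,p_2,p_3)$ and put $E=(m^2+|p|^2)^{1/2}$. We call a species \emph{normalized} if its initial distribution $\mathring f$ is supported in $\frac14\le E\le4$, and we set
$$\|\mathring f\|_l=\max_{|\alpha|\le l}\ \sup\ \jp x^l|\partial_{x,p}^\alpha\mathring f| .$$
Replacing $(m,f(p))$ by $(m/\lambda,\lambda^4f(\lambda p))$ preserves the Vlasov equation and $T$. Suppose that a distribution of any mass satisfies
\begin{equation}\label{optimal}
\iint\jp x^lE^{1+|\beta|}\,|\partial_x^\alpha\partial_p^\beta\mathring f|\,\dr p\,\dr x<\infty\qquad\text{for all }l,\alpha,\beta .
\end{equation}
By a dyadic partition of unity in $E$, rescaling and the Sobolev embedding, it is equivalent to a family of normalized species with $\sum_j\|\mathring f_j\|_l<\infty$ for all $l$. Each of these sums is bounded by finitely many of the integrals \eqref{optimal}, uniformly in the mass. From now on all species are normalized.

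\subsubsection{The mass term}
A \emph{tail} is a time-independent solution $b$ of the linearized vacuum equations on $r>0$ such that $b_{\LT}=0$ and $|\partial^\alpha b|\lesssim r^{-1-|\alpha|}\log r$ for large $r$. We fix a finite dimensional space of tails which contains
$$b^S=\frac2r(\dr t^2-\dr r^2)-4r\log r\,\dr\omega^2,\qquad b^{KS}=\frac2r\,\dr u^2 .$$
These are the linearized Schwarzschild metric in tortoise and in Kerr-Schild coordinates. To a tail we associate $h^0=\chi(\frac r{1+t})\,b$.

\subsubsection{Admissible data}
A smooth solution $D=(\mathring g,\mathring k,(m_j,\mathring f_j)_j)$ of the constraint equations on $\R^3$ is \emph{admissible} if $\sum_j\|\mathring f_j\|_l<\infty$ for all $l$ and if, for some tail $b$, all $\alpha$ and all $\delta>0$,
\begin{equation}\label{data}
|\partial^\alpha(\mathring g_{ij}-\delta_{ij}-b_{ij})|+r\,|\partial^\alpha(\mathring k_{ij}-\partial_{(i}b_{j)0})|\lesssim r^{-1-\gamma+\delta-|\alpha|},\qquad r\ge1 .
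\end{equation}
Data which are Schwarzschild up to $O(r^{-1-\gamma})$, as in \cite{LR,BFJST}, take this form with $b=Mb^S$ when written in the tortoise coordinate.

We write $D_n\to D$ if the following conditions hold. The tails converge, $(\mathring g_n,\mathring k_n)\to(\mathring g,\mathring k)$ in $C^\infty_{\rm loc}$, and \eqref{data} holds uniformly in $n$. Furthermore $m_{n,j}\to m_j$ for each $j$, and $\sum_j\|\mathring f_{n,j}-\mathring f_j\|_l\to0$ for each $l$.

\subsection{Vector fields and decay classes}
The letter $Z$ denotes any of the vector fields
$$\partial_\alpha,\qquad \Omega_{ij}=x^i\partial_j-x^j\partial_i,\qquad\Omega_{0i}=t\partial_i+x^i\partial_t,\qquad S=x^\alpha\partial_\alpha .$$
For a product $Z^I$, we denote by $I^T$ the number of translations and by $I^P$ the number of the other, homogeneous, vector fields. The iterated Lie derivative is $\Lie^I$.

A \emph{weight} is a product of powers of $\rho$, $\jp{u_+}$ and $\jp{u_-}$. We write $\phi=O_N(W)$ if $|Z^I\phi|\lesssim W$ for $|I|\le N$. We write $\phi=O^+_N(W)$ if $\phi=O_N(\rho^\delta W)$ for every $\delta>0$. The index $\infty$ means that the bound holds for every $N$. For tensors these notations refer to Cartesian components. Null components are only considered in the wave zone $\mathcal W=\{r\ge\frac{1+t}2\}$.

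\subsection{Detailed statement of the main theorem}

\begin{defi}\label{disp}
Admissible data \emph{disperse} if they are induced on $\{t=0\}$ by a smooth solution of \eqref{EV} on $\M$ for which $\dr t$ is timelike and for which $h^1=g-\eta-h^0$ satisfies, for some $0<\sigma\le\frac12$,
\begin{equation}\label{weak}
h^1=O^+_\infty\big(\rho^{-1}\jp{u_+}^{1-\sigma}\jp{u_-}^{-\gamma}\big),\qquad h^1_{LL}=O_\infty\big(\rho^{-1-\sigma}\jp u\big).
\end{equation}
\end{defi}

For $r\le t/2$ this is only a rate of about $t^{-\sigma}$. The second condition says that $u$ is asymptotically optical. There is no gauge condition, no restriction on the constants, and no assumption on the matter after the initial time.

\begin{theorem}[Main theorem, complete version]\label{main}
Let $D$ be admissible data which disperse.
\begin{enumerate}
\item The solution is future causally geodesically complete. After a change of coordinates which is the identity on $\{t=0\}$,
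\begin{equation}\label{sharp}
\begin{gathered}
h^1=O^+_\infty\big(\rho^{-1}\jp{u_-}^{-\gamma}\big),\qquad h^1_{\LT}=O^+_\infty\big(\rho^{-1-\gamma}\jp{u_+}^{\gamma}\big),\\
T=O_\infty\big(\rho^{-2}\jp u^{-1}\jp{u_-}^{-1}\big).
\end{gathered}
\end{equation}
\item Let $D_n$ be admissible data with $D_n\to D$. For all large $n$, the data $D_n$ disperse, and their solutions satisfy \eqref{sharp} with constants independent of $n$. For all $I$ and $\delta>0$,
$$\sup_{\M}\ \rho^{1-\delta}\,|Z^I(g_n-g)|\longrightarrow0 .$$
\end{enumerate}
\end{theorem}

Being complete, these solutions are the maximal future developments of their data. We give two applications.

\begin{cor}\label{small}
All admissible data in a neighbourhood of the Minkowski data disperse. The neighbourhood is defined by finitely many seminorms and does not depend on the masses $m_j$.
\end{cor}

\begin{cor}\label{large}
The admissible data which disperse and contain a closed anti-trapped surface form an open set. This set contains data without symmetry, both for purely massless and for purely massive matter. After time reversal, the developments are past causally geodesically complete and asymptotic to Minkowski space in the past, and they contain a closed trapped surface.
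\end{cor}

\begin{rem}
For massless particles, \eqref{optimal} is the optimal momentum decay of \cite{BFJST}. For massive particles, the theorems of \cite{FJS2,LT,W} use compact support or higher moments, so that Corollary \ref{small} is new already for a single mass. On the other hand, we work with smooth data which decay rapidly in $x$, and we do not count derivatives or spatial moments. The theorem does not decide which large data disperse.
\end{rem}

\subsection{Scheme of the proof}
For the first part, we show that \eqref{weak} already forces the sharp decay of $T$. The Einstein equations then say that $h^1$ is pure gauge up to quadratic terms. Removing the gauge part doubles $\sigma$, and finitely many such steps give \eqref{sharp}.

For the second part, we assume that $N$ derivatives of the perturbed metric decay like $\rho^{-1+\delta}$. We deduce that about $2N$ derivatives grow at most like a power of $\rho$ which is independent of $N$. If $N$ is large, then $N+5$ derivatives still decay almost like $\rho^{-1}$. Pointwise estimates, which may now lose derivatives, improve $\delta$ to $\delta/2$ at the cost of a large constant. This improves the bootstrap assumption outside a compact set. On that set it is improved by Cauchy stability.

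\subsection{Organization of the paper}
Section \ref{prelim} introduces the boosted frame and the pointwise estimates for the metric. Section \ref{vlasov} treats the Vlasov equation on a given metric. The first part of Theorem \ref{main} is proved in Section \ref{rate}, and the second in Sections \ref{boot}--\ref{close}. The corollaries are proved in Section \ref{appl}.

\section{Preliminaries}\label{prelim}

\subsection{Basic notations}
We put
$$\kappa=(\jp u/\rho)^{1/2},\qquad s=(\rho\jp u)^{1/2},\qquad h=g-\eta,\qquad H=g^{-1}-\eta^{-1},$$
and we raise indices with $\eta$, except on $g$. In $\mathcal W$ we have $r\sim\rho$, and outside $\mathcal W$ we have $\kappa\sim1$. The estimates take place on $\M$ or on the compact sets
$$\Omega_{t_*}=\{t\ge0,\ 2t+\jp r\le t_*\},$$
with constants independent of $t_*\geq 10$.

Over the functions of class $O_\infty(1)$, the fields $Z$ generate the same module as $\rho L$, $\jp u\Lb$, $\rho e_A$ in $\mathcal W$, and as $\rho\partial_\alpha$ outside $\mathcal W$. Hence $\phi=O_N(W)$ implies
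\begin{equation}\label{gain}
\partial\phi=O_{N-1}(W/\jp u),\qquad L\phi,\ e_A\phi=O_{N-1}(W/\rho).
\end{equation}
We cover $\mathcal W$ by cells of unit size in the coordinates $(\log\rho,\arsinh u,\omega)$, and its complement by Euclidean cubes of side comparable to $\rho$, rescaled to unit size. On each cell the fields $Z$ are uniformly smooth and span the tangent space, and every weight is comparable to a constant. The domains $\Omega_{t_*}$ are uniformly Lipschitz in these cells. So the Sobolev inequality bounds $|\phi|$ by the $L^2(\dr t\,\dr x)$ norms of $Z^I\phi$, $|I|\le3$, on neighbouring cells, and interpolation gives
\begin{equation}\label{interp}
\phi=O_N(W),\quad\phi=O_{N+M}(W\rho^{c})\quad\Longrightarrow\quad\phi=O_{N+i}(W\rho^{ci/M}),\qquad0\le i\le M .
\end{equation}

\subsection{The boosted frame}
The function and the vector field
$$\tau=\arsinh(t+r)+\arsinh(t-r),\qquad X=\rho L+\jp u\Lb=-s^2\nabla\tau$$
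are smooth on $\M$. They satisfy $1\le e^\tau\lesssim\rho^2$, $X\tau=4$ and $\eta(X,X)=-4s^2$. Let $\mathbf n=X/2s$, and let $|\cdot|_*$ be the norm on tensors defined by the Riemannian metric $\eta+2\,\mathbf n\otimes\mathbf n$. In $\mathcal W$ it is equivalent to the size of the \emph{boosted components}, that is, the components in the frame
$$(\kappa^{-1}L,\ \kappa\Lb,\ e_1,\ e_2).$$
Outside $\mathcal W$ it is equivalent to the Euclidean norm.

Consider weights $W_2\lesssim W_1\lesssim W_0$ with $\kappa^2W_0\lesssim W_1$ and $\kappa^2W_1\lesssim W_2$. We say that a symmetric tensor $A$ has \emph{type} $(W_0,W_1,W_2)$ to order $N$ if $A=O_N(W_0)$, $A_{LA}=O_N(W_1)$ and $A_{LL}=O_N(W_2)$.

\begin{lemma}\label{frame}
The following properties hold.
\begin{enumerate}
\item $|\nabla X|_*+s|\nabla\mathbf n|_*+s|\nabla\log\rho|_*+s|\nabla\log\jp u|_*\lesssim1$ and $|\dr u|_*\sim\kappa$.
\item $|\partial_\alpha|_*+|\nabla Z|_*\lesssim\kappa^{-1}$ and $|Z|_*\lesssim s\kappa^{-1}$.
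\item In $\mathcal W$, the sum $\sum_{|I|\le N}|\Lie^IA|_*$ is equivalent to the sum of the $Z$-derivatives of order at most $N$ of the boosted components of a tensor $A$. Everywhere, $s|\nabla A|_*\lesssim\sum_{|I|\le1}|\Lie^IA|_*$.
\item If $A$ has type $(W_0,W_1,W_2)$ to order $N$, then to order $N-1$ the tensor $\Lie_ZA$ has the same type, and $\partial_\alpha A$ has type $\jp u^{-1}(W_0,W_1,W_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only $\mathcal W$ needs to be considered. The null frame is parallel along $L$ and $\Lb$. Moreover $\nabla_AL=-\nabla_A\Lb=e_A/r$, and $r\nabla_Ae_B$ has coefficients $O_\infty(1)$ in the null frame. This gives (1), and it shows that the connection coefficients of the boosted frame are $O_\infty(1/s)$.

For (2), expand $Z$ in $\rho L,\jp u\Lb,\rho e_A$. The tensor $\nabla Z$ is a multiple of $\eta$ plus a constant $2$-form, so it has no $LL$ component.

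With coefficients $O_\infty(1)$, we have
$$[Z,L]\in\operatorname{span}(L,\kappa^2e_B),\quad[Z,e_A]\in\operatorname{span}(L,e_B,\kappa^2\Lb),\quad[Z,\Lb]\in\operatorname{span}(e_B,\Lb).$$
For a translation, all coefficients in the null frame are $O_\infty(1/r)=O_\infty(\kappa^2/\jp u)$. Together with \eqref{gain} this gives (4). It also shows that the brackets of $Z$ with the boosted frame have coefficients $O_\infty(1)$ in that frame. Since $s$ times a boosted frame vector belongs to the module generated by the $Z$, we obtain (3).
\end{proof}

We call $g$ \emph{uniformly hyperbolic} if $g$ and $g^{-1}$ are bounded and $g^{00}$ is negative and bounded away from zero. For such metrics we use a weak and a strong decay hypothesis.
\begin{itemize}
\item[$(\mathrm W_N)$] For some $\sigma>0$, the Cartesian and the boosted components of $h$ are $O_N(\rho^{-\sigma})$.
\item[$(\mathrm S_{N,\delta})$] $h=O_N(\rho^{-1+\delta})$ and $h_{\LT}=O_N(\rho^{-1+\delta}\kappa^{2\gamma})$, where $0<\delta\le\gamma/4$.
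\end{itemize}
The strong hypothesis implies the weak one with $\sigma=\gamma/2$. The bounds \eqref{weak} imply $(\mathrm W_N)$ for all $N$, with $\sigma/2$ in place of $\sigma$.

In both frames, the components of $H$ are smooth functions of those of $h$ and vanish at $h=0$. Thus under $(\mathrm W_N)$ the tensor $H$ has type $\rho^{-\sigma}(1,\kappa,\kappa^2)$. Under $(\mathrm S_{N,\delta})$ it has type $\rho^{-1+\delta}(1,\kappa^{2\gamma},\kappa^{2\gamma})$, because $H+h=O_N(\rho^{-2+2\delta})$.

\subsection{The null structure of the Ricci tensor}
Let $\Gamma_\nu(g)=g^{\alpha\beta}(\partial_\alpha g_{\beta\nu}-\frac12\partial_\nu g_{\alpha\beta})$ and $\widetilde\Box_g=g^{\alpha\beta}\partial_\alpha\partial_\beta$. Then
\begin{equation}\label{ricci}
2\Ric_{\mu\nu}=-\widetilde\Box_gh_{\mu\nu}+2\partial_{(\mu}\Gamma_{\nu)}+Q_{\mu\nu}=-\Box h_{\mu\nu}+2\partial_{(\mu}\Gamma_{\nu)}+\mathcal N_{\mu\nu}(h).
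\end{equation}
Here $Q$ is a sum of contractions of $g^{-1}\otimes g^{-1}\otimes\nabla h\otimes\nabla h$, and $\mathcal N=Q-H^{\alpha\beta}\partial_\alpha\partial_\beta h$. We denote by $\Gamma^{\rm lin}$ and $\mathcal R$ the linearizations of $\Gamma$ and $\Ric$ at $\eta$. The next lemma is the weak null condition of \cite{LR}.

\begin{lemma}\label{null}
Under $(\mathrm S_{N+2,\gamma/4})$ we have
$$\mathcal N(h)=P\,\dr u\otimes\dr u+O_N\big(\rho^{-2}\jp u^{-2+\gamma/2}\big)\quad\text{in }\mathcal W,$$
where $P$ is a quadratic form in $\Lb(h_{AB})$ and $\Lb(h_{L\Lb})$. Outside $\mathcal W$ the same holds with $P=0$.
\end{lemma}

\begin{proof}
Note that $\rho^{-2+\gamma/2}\kappa^{2\gamma}\jp u^{-2}\le\rho^{-2}\jp u^{-2+\gamma/2}$. By \eqref{gain}, this covers all terms outside $\mathcal W$. In $\mathcal W$ it covers the cubic terms, the terms with a derivative $L$ or $e_A$, and the terms with a component $\LT$. In particular it covers $H^{\alpha\beta}\partial_\alpha\partial_\beta h$.

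We are left with $\eta$-contractions of $\dr u\otimes\dot h\otimes\dr u\otimes\dot h$, where $\dot h$ is $\frac12\nabla_{\Lb}h$ with its $\LT$ components removed. As an endomorphism, $\dot h$ maps $\dr u$ to a constant times $\dot h_{L\Lb}\,\dr u$. Start at one factor $\dr u$ and follow the contracted indices. If the chain ends at the other factor $\dr u$, the term vanishes because $\dr u$ is null. Otherwise both chains end at free indices. The term is then $\dr u\otimes\dr u$ times a polynomial in $\dot h_{L\Lb}$, $\tr\dot h$ and $\tr\dot h^2$. Since $\dot h_{\LT}=0$, these traces involve only $\dot h_{AB}$ and $\dot h_{L\Lb}$.
\end{proof}

\subsection{Pointwise estimates for the wave equation and the gauge condition}
For $0\le\beta<1$ let $W_\beta=\jp{u_+}^\beta\jp{u_-}^{-\gamma}$.

\begin{lemma}\label{wave}
Suppose that $\Box\psi=O_N^+(\rho^{-2}\jp u^{-1}W_\beta)$, and that $\psi=O^+_{N+1}(\rho^{-1-\gamma})$ at the points of $\{t=0\}$. Then $\psi=O_N^+(\rho^{-1}W_\beta)$.
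\end{lemma}

\begin{proof}
By commutation it suffices to treat $N=0$. By Kirchhoff's formula the data contribute $O^+_0(\rho^{-1}\jp u^{-\gamma})$. The fundamental solution is positive, so the source can be replaced by its radial majorant. For any $\delta>0$ it contributes at most a constant times
$$\frac1r\int_{|u|}^{t+r}\jp{\underline u}^{-1+\delta}\,\dr\underline u\int_{-\infty}^u\jp{u'}^{-1}W_\beta(u')\,\dr u'\ \lesssim\ \rho^{-1+\delta}\,W_\beta\log(2+\rho).\qedhere$$
\end{proof}

\begin{lemma}\label{gauge}
Let $\psi=O^+_{N+1}(\rho^{-1}W_\beta)$ be a symmetric tensor with $\Gamma^{\rm lin}(\psi)=O^+_N(\rho^{-2}W_\beta)$. Then $\psi_{\LT}=O_N^+(\rho^{-1-\gamma}\jp{u_+}^{\beta+\gamma})$.
\end{lemma}

\begin{proof}
For $V\in\{L,e_A\}$, the component $\Gamma^{\rm lin}(\psi)_V$ equals $-\frac12\Lb(\psi_{LV})$ plus derivatives of $\psi$ along $L$ and $e_A$. Hence $\Lb(\psi_{LV})=O_N^+(\rho^{-2}W_\beta)$. This bounds all derivatives of $\psi_{LV}$ which contain a factor $\jp u\Lb$. The fields $\rho L$ and $\Omega_{ij}$ commute with $\Lb$. For these we integrate along $\Lb$ from $t=0$, where $u=-r$. Up to a factor $\rho^\delta$, this gives $\rho^{-1-\gamma}+\rho^{-2}\jp{u_+}^{1+\beta}$.
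\end{proof}

\section{The Vlasov field on a decaying metric}\label{vlasov}

In this section $g$ is a given metric on $\M$ which satisfies $(\mathrm W_N)$ for some $N\ge2$, and $f$ solves the Vlasov equation for one normalized species. All constants are independent of its mass.

The results also hold for a metric given only on $\Omega_{t_*}$, with $t_*$ large. Indeed, apply Stein's extension operator cell by cell, to the null components of $h$ in $\mathcal W$ and to the Cartesian components elsewhere. This preserves the hypotheses. It does not change $f$ in $\Omega_{t_*}$, because the top of $\Omega_{t_*}$ is spacelike.

\subsection{The Hamiltonian}
Let $v=p/E$, and let $w=-E\,\dr t+p_i\,\dr x^i$ be the flat momentum. We write the momentum covector as $p=w-\Hh\,\dr t$. Parametrized by $t$, the Vlasov equation is
$$\T f=\T_0f+\{\Hh,f\}=0,\qquad\T_0=\partial_t+v\cdot\partial_x,\qquad\{\Hh,f\}=\partial_p\Hh\cdot\partial_xf-\partial_x\Hh\cdot\partial_pf .$$
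Its flow preserves $\dr x\,\dr p$. Put $A=H(w,w)$, $B=H(w,\dr t)$ and $C=H^{00}$. Outside a compact set, the mass shell relation gives
\begin{equation}\label{ham}
p^0:=g^{-1}(p,\dr t)=\sqrt{(E+B)^2+A(1-C)},\qquad\Hh=\frac A{E+B+p^0}.
\end{equation}
The fibre measure is $\dr\mu=|\det g|^{-1/2}\dr p/p^0$.

We denote by $\Zh$ the fields $\partial_\alpha$, $S$ and the complete lifts
$$\widehat\Omega_{ij}=\Omega_{ij}+p_i\partial_{p_j}-p_j\partial_{p_i},\qquad\widehat\Omega_{0i}=\Omega_{0i}+E\partial_{p_i}.$$
The Lie derivative of $w$ along $S$ is $w$, and along the other fields it vanishes. Finally, let
$$q=1-v\cdot\omega,\qquad\Theta=\frac1\rho+\frac q{\jp u},\qquad y=x-tv .$$
The vector $w/E$ equals $L-q\partial_r$ plus an angular part of length at most $\sqrt{2q}$. It follows that
\begin{equation}\label{wnorm}
|w|_*\sim E(\kappa+q/\kappa)=Es\Theta .
\end{equation}
Since $tq=u+y\cdot\omega$ and $\rho\lesssim t+\jp u$, we also have
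\begin{equation}\label{theta}
1\le\rho\,\Theta\lesssim1+|y|/\jp u .
\end{equation}

\begin{lemma}\label{symbol}
Let $E\sim1$ and $|J|\le N$. Then $|\Zh^J\Hh|\lesssim\jp u^{1-J^T}\rho^{-\sigma}\Theta$. Under $(\mathrm S_{N,\delta})$, we have $|\Zh^J\Hh|\lesssim\jp u^{-J^T}\rho^\delta\kappa^{2\gamma}\Theta$.
\end{lemma}

\begin{proof}
On a compact set of spacetime, this follows from uniform hyperbolicity. Elsewhere we use \eqref{ham}. If $H$ has type $(W_0,W_1,W_2)$, then Lemma \ref{frame}(4) and the decomposition of $w$ give
$$|\Zh^JA|\lesssim\jp u^{-J^T}\big(W_2+\sqrt q\,W_1+q\,W_0\big).$$
The bracket is bounded by $\rho^{-\sigma}(\kappa^2+q)$ in the first case and by $\rho^{-1+\delta}(\kappa^{2\gamma}+q)$ in the second. The derivative $\Zh^J$ of $(E+B+p^0)^{-1}$ is $O(\jp u^{-J^T})$.
\end{proof}

\subsection{The characteristics}
The coordinates $(y,p)$ are canonical, and in them the Hamiltonian is $\Hh$. A computation gives
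\begin{equation}\label{ypfields}
t\partial_t|_{y}=S-y\cdot\partial_x,\qquad E\partial_{p_i}|_y=\widehat\Omega_{0i}-v_iS+v_i\,y\cdot\partial_x-y_i\partial_t,\qquad\partial_y=\partial_x .
\end{equation}
Let $x_0=x_0(t,x,p)$ be the initial position of the characteristic through $(t,x,p)$.

\begin{lemma}\label{char}
Outside a compact set, and with absolute constants,
\begin{equation}\label{Ttau}
|p|_*\sim Es\Theta,\qquad\T\tau\sim\Theta,\qquad|\T\log\rho|+|\T\log\jp u|\lesssim\Theta .
\end{equation}
Along every characteristic we have $E(t)\sim E(0)$ and, for each $\epsilon>0$,
\begin{gather}
\int_0^\infty\rho^{-\epsilon}\Theta\,\dr t\lesssim1,\qquad\int_0^t\Theta\,\dr t'\lesssim\log(2+\rho),\label{integ}\\
\jp{u_-}\lesssim\jp{x_0}\lesssim\rho,\qquad\sup_{t'\le t}\jp{u(t')}\lesssim\jp{x_0}+\jp{u_+},\label{umono}\\
|y|\lesssim\jp{x_0}+\jp{u_+}^{1-\sigma/2},\qquad\rho\,\Theta\lesssim\jp{x_0}.\label{ybound}
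\end{gather}
The metric is future causally geodesically complete.
\end{lemma}

\begin{proof}
The function $\Hh$ is homogeneous of degree one in $(m,p)$, so Lemma \ref{symbol} applies to $\Hh/E$ at any energy. It gives $|\Hh\,\dr t|_*\lesssim\rho^{-\sigma}Es\Theta$, and \eqref{wnorm} yields the first relation. The covector $s\,\dr\tau$ is uniformly timelike in the boosted frame, and $p$ is future causal. Hence $g^{-1}(p,s\,\dr\tau)\sim|p|_*$, which is the second relation. The third follows from Lemma \ref{frame}(1).

A characteristic spends a bounded time in a compact set, and $e^\tau\lesssim\rho^2$. This proves \eqref{integ}. Since $|\T\log E|\lesssim\rho^{-\sigma}\Theta$, we get $E(t)\sim E(0)$. Thus $p^0$ is bounded, and the affine parameter tends to infinity with $t$.

Next, $g^{-1}(p,\dr u)=Eq+O(E\rho^{-\sigma}\jp u\Theta)$, so that $\T\arsinh u\gtrsim-\rho^{-\sigma}\Theta$. Therefore $\arsinh u$ can decrease only by a bounded amount. As speeds are bounded, \eqref{umono} follows. Finally, \eqref{ypfields} gives $|\T y|\lesssim(\jp u+|y|)\rho^{-\sigma}\Theta$. Gr\"onwall's inequality, \eqref{umono} and \eqref{theta} then give \eqref{ybound}.
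\end{proof}

\subsection{Commutation of the Vlasov equation}
Substituting $E\partial_{p_i}=\widehat\Omega_{0i}-\Omega_{0i}$ in the Poisson bracket, we find
\begin{equation}\label{bracket}
E\{\Hh,f\}=\sum_i\big(\widehat\Omega_{0i}\Hh\,\partial_if-\partial_i\Hh\,\widehat\Omega_{0i}f\big)+S\Hh\,\partial_tf-\partial_t\Hh\,Sf .
\end{equation}
Each product contains exactly one translation and one homogeneous vector field.

\begin{lemma}\label{comm}
For $|I|\ge1$, the function $\T\Zh^If+\{\Zh^I\Hh,f\}$ is a sum of terms $c(p)\,\Zh^J\Hh\;\Zh^Kf$, where $c$ is smooth and
\begin{equation}\label{indices}
|J|,|K|\le|I|,\qquad|J|+|K|\le|I|+2,\qquad K^P\le I^P+1,\qquad J^T\ge1+K^P-I^P .
\end{equation}
The terms of $\{\Zh^I\Hh,f\}$ have the same form, except that $|J|=|I|+1$.
\end{lemma}

\begin{proof}
We have $\T_0\Zh=(\Zh+c_Z)\T_0$, where $c_Z=1$ for $S$, $c_Z=v_i$ for $\widehat\Omega_{0i}$, and $c_Z=0$ otherwise. Apply these operators to $\T_0f=-\{\Hh,f\}$ and use \eqref{bracket}. After reordering, the terms with $|I|+1$ derivatives on one factor are $\{\Hh,\Zh^If\}$ and $\{\Zh^I\Hh,f\}$. Translations annihilate functions of $p$, and commutators preserve the number of translations. Hence all terms satisfy $J^T+K^T=I^T+1$ and $J^P+K^P\le I^P+1$. Together with $|K|\le|I|$, this gives \eqref{indices}.
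\end{proof}

\begin{lemma}\label{fpoint}
Let $|I|\le N-1$. There is $c\geq0$ such that, for every $d$,
$$|\Zh^If|\lesssim\|\mathring f\|_{d+N}\,\jp{x_0}^{-d}\rho^{c}.$$
Under $(\mathrm S_{N,\delta})$, we have
$$|\Zh^If|\lesssim\|\mathring f\|_{d+N}\,\jp{x_0}^{-d}\big(\jp{x_0}+\jp u\big)^{2\delta I^P}.$$
\end{lemma}

\begin{proof}
At $t=0$ the bounds follow from the equation. Along a characteristic, we apply Gr\"onwall's inequality to $\sum_I\lambda^{-I^P}|\Zh^If|$.

For the first bound, take $\lambda=\jp u$. By \eqref{indices} and Lemma \ref{symbol}, $|\Zh^J\Hh|\lambda^{K^P-I^P}\lesssim\Theta$. We conclude with \eqref{Ttau} and \eqref{integ}.

For the second, take $\lambda=(\jp{x_0}+\sup_{t'\le t}\jp{u(t')})^{2\delta}$. This function is nondecreasing, and $\jp u^{2\delta}\le\lambda\lesssim\rho^{2\delta}$. Either $K^P<I^P$ or $J^T\ge1$, so that
\begin{equation}\label{hier}
|\Zh^J\Hh|\,\lambda^{K^P-I^P}\lesssim\rho^\delta\kappa^{2\gamma}\Big(\frac1\lambda+\frac\lambda{\jp u}\Big)\Theta\lesssim\big(\rho^{-\delta}+\rho^{3\delta-\gamma}\big)\Theta\lesssim\rho^{-\delta}\Theta .
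\end{equation}
This is integrable by \eqref{integ}.
\end{proof}

\subsection{Decay of the energy-momentum tensor}
The losses in Lemma \ref{fpoint} disappear after integration in $p$.

\begin{prop}\label{Tdecay}
Assume $(\mathrm W_{N+2})$, with $N\geq0$. There is an integer $l$ such that, for every smooth function $\varphi$ of $(E,p)$,
$$\int f\varphi\,\dr p=O_N\big(\|\mathring f\|_l\;\rho^{-2}\jp u^{-1}\jp{u_-}^{-1}\big).$$
The energy-momentum tensor of $f$ satisfies the same bound.
\end{prop}

\begin{proof}
The integrand of the energy-momentum tensor depends smoothly on the parameter $g(t,x)$. So the last statement follows from the first and the chain rule.

By a dyadic decomposition we may assume that $\jp{x_0}\sim R\ge1$ on the support. It then suffices to prove the bound $\rho^{-2}\jp u^{-1}\|\mathring f\|_{C^N}$ with a constant which is polynomial in $R$, since $\jp{u_-}\lesssim R$. We suppress the factor $\|\mathring f\|_{C^N}$. On any time interval of length polynomial in $R$, the bound follows from the first part of Lemma \ref{fpoint}.

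\emph{Step 1: the flow at late times.} Put $\mu(t)=1+m^2t$. For $E\sim1$ we have
$$t(1-|v|)\sim m^2t,\qquad|u-t(1-|v|)|\le|y| .$$
By \eqref{ybound}, it follows that $\jp u\lesssim R+\mu$ on the support of $f$. Hence, for any small $c_0>0$, the support is contained in $|y|\le C_0R+c_0\mu$ for some $C_0$.

Fix $c_0$ small. For $t\ge R$, cut off $\Hh$ smoothly to the region where $E\sim1$ and $|y|\le2(C_0R+c_0\mu)$, without changing it on the support of $f$. In this region $\rho\sim t$ and $\mu/R\lesssim\jp u\lesssim R\mu$. By Lemma \ref{symbol}, \eqref{theta} and \eqref{ypfields}, we have in the coordinates $(t,y,p)$
$$|(t\partial_t)^i\partial_p^\alpha(\mu\partial_y)^\beta\Hh|\lesssim R^{c}\mu\,t^{-1-\sigma},\qquad i+|\alpha|+|\beta|\le N+2 .$$

Let $C_1$ be a large constant and let $\varepsilon=(C_2R)^{-1}$, with $C_2\gg C_1$. Choose $t_1$, polynomial in $R$, such that $R^ct_1^{-\sigma}\ll\varepsilon$. We apply Gr\"onwall's inequality to Hamilton's equations for $(y/\mu,p)$ and to their derivatives, using that $\mu$ is nondecreasing. The flow from time $t_1$ then has the form
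$$y(t)=y_1+\mu(t)\,a(t,y_1,p_1),\qquad p(t)=p_1+a'(t,y_1,p_1).$$
Here $a$ and $a'$ are $O(\varepsilon)$, together with their derivatives of order at most $N+1$ in $(\log t,y_1,p_1)$. In particular $p_1\mapsto p$ is a diffeomorphism for fixed $(t,y_1)$. Since the flow preserves volume,
\begin{equation}\label{push}
\int f\varphi\,\dr p=\iint F(t,y_1,p)\;\delta_0\big(x-tv(p)-y_1-\mu a\big)\,\dr y_1\,\dr p ,
\end{equation}
where $\delta_0$ is the Dirac mass. The function $F$ is supported where $E\sim1$ and $|y_1|\lesssim R+m^2t_1$. By Lemma \ref{fpoint} and \eqref{ypfields} at time $t_1$, its derivatives of order at most $N$ in $(\log t,y_1,p)$ are bounded polynomially in $R$. It remains to consider $t\ge C_1t_1$.

\emph{Step 2: the case $m^2t\le C_1R$.} Here $\mu\varepsilon$ is small, so $y_1\mapsto y_1+\mu a$ is close to the identity. Thus \eqref{push} equals $\int F'(t,x-tv,p)\,\dr p$, where $F'$ obeys the same bounds as $F$ and is supported in $|y|\lesssim R$. By \eqref{ypfields}, the derivatives $\Zh^IF'$ are bounded polynomially in $R$. On the support, $|v|\ge\frac12$ and the direction of $p$ lies in a cap of radius $O(R/t)$. Integrating the vertical parts of the $\Zh$ by parts, we obtain the bound $R^ct^{-2}$. Since $\jp u\lesssim R$ on the support, this suffices.

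\emph{Step 3: the case $m^2t\ge C_1R$.} Now $\zeta=(y_1+\mu a)/(m^2t)$ is small, together with its derivatives in $(\log t,p)$. Define $p'$ by $v(p')=v(p)+m^2\zeta$, that is,
$$p'=\frac{v+m^2\zeta}{(E^{-2}-2v\cdot\zeta-m^2|\zeta|^2)^{1/2}} .$$
This expression is smooth uniformly in $m$, and it equals $p$ at $\zeta=0$. So for fixed $y_1$, the map $p\mapsto p'$ is close to the identity. We change variables and integrate in $y_1$. Since $\det(\partial v/\partial p)=m^2E^{-5}$, the integral \eqref{push} becomes
$$\int F''(t,p')\,\delta_0(x-tv(p'))\,\dr p'=\frac{(E^5F'')(t,p')}{m^2t^3}\bigg|_{p'=mx/\sqrt{t^2-r^2}}\ ,$$
where $F''$ obeys the same bounds as $F$. On the support, $\rho\sim t$ and $u\sim m^2t\ge1$. There the functions $m(t,x)/\sqrt{t^2-r^2}$ are $O_\infty(1)$, and $m^{-2}t^{-3}\sim\rho^{-2}\jp u^{-1}$.
\end{proof}

The proof applies equally to data supported in $\frac18\le E\le8$. Take $N=0$, and let $\mathring f$ be $\jp x^{-d_0}$ times a cut-off in $E$. Under $(\mathrm W_2)$, we obtain for some $d_0$
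\begin{equation}\label{volume}
\int\jp{x_0}^{-d_0}\,\dr p\lesssim\rho^{-2}\jp u^{-1}.
\end{equation}
Here and below, such integrals are taken over the characteristics with initial energy in $[\frac14,4]$.

\section{Improvement of the decay rate}\label{rate}

We prove the first part of Theorem \ref{main}. Completeness follows from Lemma \ref{char}. Summing Proposition \ref{Tdecay} over the species gives
\begin{equation}\label{Ricbound}
T,\ \Ric(g)=O_\infty\big(\rho^{-2}\jp u^{-1}\jp{u_-}^{-1}\big).
\end{equation}

\begin{prop}\label{double}
Assume \eqref{Ricbound} and $h^1=O^+_\infty(\rho^{-1}W_\beta)$, with $0\le\beta<1$. Let $\beta'=\max(2\beta-1,0)$. There is a diffeomorphism of $\M$, equal to the identity on $\{t=0\}$, after which $\dr t$ is still timelike, \eqref{Ricbound} still holds, and
$$h^1=O^+_\infty(\rho^{-1}W_{\beta'}),\qquad h^1_{\LT}=O^+_\infty\big(\rho^{-1-\gamma}\jp{u_+}^{\beta'+\gamma}\big).$$
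\end{prop}

\begin{proof}
The tensor $\mathcal Rh^0$ is $O_\infty^+(\rho^{-3})$ and vanishes in $\mathcal W$. By \eqref{gain}, the nonlinear part $\Ric(g)-\mathcal Rh$ is $O^+_\infty(\rho^{-2}\jp u^{-2}\jp{u_+}^{2\beta})$. Therefore
$$\mathcal Rh^1=O^+_\infty\big(\rho^{-2}\jp u^{-1}W_{\beta'}\big).$$
Solve $\Box\xi=\Gamma^{\rm lin}(h^1)$ with zero Cauchy data, and put $\psi=h^1-\Lie_\xi\eta$. Then $\Gamma^{\rm lin}(\psi)=0$ and $\Box\psi=-2\mathcal Rh^1$. On $\{t=0\}$, the equation for $\xi$ shows that $\psi=O^+_\infty(\rho^{-1-\gamma})$. By Lemmas \ref{wave} and \ref{gauge}, $\psi$ satisfies the two bounds claimed for $h^1$.

Each second derivative of $\xi$ is a linear combination of first derivatives of $\Lie_\xi\eta=h^1-\psi$. Thus $\partial^2\xi=O_\infty^+(\rho^{-1}\jp u^{-1}W_\beta)$. Integrating twice along the ingoing rays from $t=0$, we get
$$\partial\xi=O^+_\infty(\rho^{-1}W_\beta),\qquad\xi=O^+_\infty\big(\rho^{-\gamma}+\rho^{-1}\jp{u_+}^{1+\beta}\big).$$
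In particular $\xi=O_\infty(\rho^{-\epsilon}\jp u)$ for some $\epsilon>0$.

Cut off $\xi$ so that it vanishes on a large ball. Then $\Phi=\mathrm{id}-\xi$ is a diffeomorphism of $\M$. It is $C^1$-close to the identity, and in the unit cells it is close to the identity with bounded derivatives. So composition with $\Phi$ preserves all decay classes, and $\dr t$ is timelike for $\Phi^*g$. By Taylor's formula, $\Phi^*g-\eta-h^0-\psi$ consists of a compactly supported term and terms of the types $\xi\,\partial h$, $\partial\xi\,\partial\xi$ and $h\,\partial\xi$. They are all
$$O^+_\infty\big(\rho^{-1-\gamma}+\rho^{-2}\jp{u_+}^{2\beta}\big)\subset O^+_\infty\big(\rho^{-1-\gamma}\jp{u_+}^{\beta'+\gamma}\big),$$
which is compatible with both bounds.
\end{proof}

We start from $\beta=1-\sigma$. Each application of the proposition doubles $1-\beta$, until $\beta=0$ is reached. After finitely many steps we obtain \eqref{sharp}.

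\section{The gauge and the bootstrap assumption}\label{boot}

We turn to the second part of Theorem \ref{main}. We now denote the given solution by $g_\infty$, in coordinates in which \eqref{sharp} holds. Constants will be independent of $n$ for $n$ large, and we often omit the index $n$.

\subsection{The reduced equations}
Let $\hat g=\eta+\hat h:=g_\infty+h^0_n-h^0_\infty$. For large $n$ this metric is uniformly hyperbolic. By \eqref{sharp},
\begin{equation}\label{ref}
\hat h=O^+_\infty(\rho^{-1}),\qquad\hat h_{\LT}=O^+_\infty(\rho^{-1}\kappa^{2\gamma}),\qquad\Ric(\hat g)=O^+_\infty\big(\rho^{-2}\jp u^{-1}\jp{u_-}^{-1}\big).
\end{equation}
We impose the gauge condition $\Gamma(g)=\Gamma(\hat g)$. By \eqref{ricci}, the reduced equations are
\begin{equation}\label{reduced}
\widetilde\Box_gh_{\mu\nu}=Q_{\mu\nu}+2\partial_{(\mu}\Gamma_{\nu)}(\hat g)-2\sum_j\int f_j\,(\Pi_j)_{\mu\nu}\,\dr p,\qquad\Pi_j=\frac{p\otimes p+\frac12m_j^2\,g}{p^0\,|\det g|^{1/2}},
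\end{equation}
together with $\T f_j=0$.

At $t=0$ we take $g_{ij}=\mathring g_{ij}$ and $g_{0\mu}=\hat g_{0\mu}$. The derivatives $\partial_tg_{ij}$ are determined by $\mathring k$, and $\partial_tg_{0\mu}$ by the gauge condition. The constraints and the Bianchi identity then propagate the gauge condition. Computing higher time derivatives from the equations, we deduce from \eqref{data} and \eqref{ref} that
\begin{equation}\label{psidata}
\psi:=g-\hat g=O^+_\infty(\rho^{-1-\gamma})\quad\text{on }\{t=0\}.
\end{equation}

We use the standard local theory \cite{CB,R,S} only on the compact sets $\Omega_{t_*}$. Smooth solutions exist locally, are unique, and depend continuously on the data. They can be continued as long as the metric is uniformly hyperbolic and bounded in $C^2$ and the top boundary is uniformly spacelike. The Vlasov equations are linear, with coefficients smooth in $(m_j,p)$ on the compact set $E\sim1$. Hence the usual iteration applies with $(f_j)_j\in\ell^1(H^l)$, and the dependence on the masses is continuous as well. In particular, for every large $t_*$, the solution $g_n$ exists on $\Omega_{t_*}$ when $n$ is large, and
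\begin{equation}\label{cauchy}
g_n\to g_\infty\quad\text{in }C^\infty(\Omega_{t_*}).
\end{equation}

\subsection{The choice of parameters}
The order of the choices matters.
\begin{enumerate}
\item Choose $K_*$ such that $g_\infty$ satisfies $(\mathrm S_{2,\gamma/4})$, including uniform hyperbolicity, with constant $K_*/2$.
\item Let $\Lambda$ be the constant of Proposition \ref{top} below. It depends only on $K_*$ and on the bounds for the initial distributions.
\item Choose $N\geq10$ with $5(\Lambda+10)/(N-5)\le\gamma/8$, and put $\delta=\gamma/(200N^2)$.
\item Choose $K$ such that $g_\infty$ satisfies $(\mathrm S_{N,\delta})$ with constant $K/3$.
\end{enumerate}
The bootstrap assumption is that the solution exists on $\Omega_{t_*}$ and that
\begin{equation}\label{BA}
g\text{ satisfies }(\mathrm S_{N,\delta})\text{ on }\Omega_{t_*}\text{ with constant }K .
\end{equation}
Let $t_n$ be the supremum of all such $t_*$. By \eqref{cauchy}, $t_n\to\infty$.

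For large $n$, the assumption \eqref{BA} implies that
\begin{equation}\label{BAstar}
g\text{ satisfies }(\mathrm S_{2,\gamma/4})\text{ on }\Omega_{t_*}\text{ with constant }K_* .
\end{equation}
Indeed, this holds outside a fixed compact set because $\delta<\gamma/4$, and it holds on that set by \eqref{cauchy}.

\section{The top order estimates}\label{toporder}

\begin{prop}\label{top}
There is a constant $\Lambda$, depending only on $K_*$ and on the bounds for the initial distributions, with the following property. If $N\ge10$, $\delta=\gamma/(200N^2)$, and \eqref{BA}--\eqref{BAstar} hold, then $h=O_{2N-5}(\rho^{\Lambda+8})$.
\end{prop}

In this section, $C_*$ denotes constants which have the same dependence as $\Lambda$. The constants $C$, and those implied by $\lesssim$, may also depend on $N$, $K$ and the bounds for $\hat h$. We work outside the compact set $\mathcal K=\{\rho\le R\}$, where $R$ is large and is chosen last. The contributions of a neighbourhood of $\mathcal K$ and of the initial data are bounded, by \eqref{cauchy} and \eqref{psidata}. We denote such bounds by $C_R$; they may depend on all parameters except $n$ and $t_*$.

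\subsection{The energy norms}
For $|I|\le2N-2$, let
$$\phi_I=\Lie^Ih,\qquad U_I=|\phi_I|_*+s|\nabla\phi_I|_*,\qquad G_{I,j}=\Zh^If_j .$$
We put $a_I=2\delta(I^P+6N|I|)\le1$ and $\varpi_I=e^{-\Lambda\tau}\rho^{-12-2a_I}$. These exponents satisfy
\begin{equation}\label{aI}
a_J-a_I\le4\delta N\quad\text{if }|J|\le|I|,\qquad a_J-a_I\le-8\delta N\quad\text{if }|J|<|I| .
\end{equation}
Let $d=d_0+4$, where $d_0$ is given by \eqref{volume} under the assumption \eqref{BAstar}. For functions on spacetime and on phase space respectively, we define
$$\|U\|_I^2=\int_{\Omega_{t_*}}\varpi_I\,U^2\,\dr x\,\dr t,\qquad\tn G_I^2=\int_{\Omega_{t_*}}\!\int\varpi_I\,\rho^2\,\Theta\,\jp{x_0}^d\,G^2\,\dr p\,\dr x\,\dr t .$$
The two fields are coupled through the quantities
$$\mathcal AG=s^2\kappa^2\int\jp{x_0}^2|G|\,\dr p,\qquad\mathcal BU=\kappa\,\jp{x_0}^{-d}\,U .$$

\begin{lemma}\label{coupling}
We have $\|\mathcal AG\|_I\le C_*\tn G_I$ and $\tn{\Theta^{-1}\mathcal BU}_I\le C_*\|U\|_I$.
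\end{lemma}

\begin{proof}
We use $s\kappa=\jp u$, $\rho\Theta\ge1$ and \eqref{volume}. By the Cauchy-Schwarz inequality,
$$(\mathcal AG)^2\le C_*\frac{\jp u^3}{\rho^2}\int\jp{x_0}^dG^2\,\dr p\le C_*\int\rho^2\Theta\jp{x_0}^dG^2\,\dr p .$$
Moreover,
$$\int\rho^2\Theta^{-1}\jp{x_0}^d(\mathcal BU)^2\,\dr p\le\rho^3\kappa^2U^2\int\jp{x_0}^{-d}\,\dr p\le C_*U^2 .\qedhere$$
\end{proof}

\subsection{Energy inequalities}

\begin{lemma}\label{energy}
If $\Lambda$ exceeds an absolute constant and $R$ is large, then
$$\Lambda\|U_I\|_I\le C_*\big\|\mathbf 1_{\mathcal K^c}\,s^2|\widetilde\Box_g\phi_I|_*\big\|_I+C_R,\qquad\Lambda\sum_j\tn{G_{I,j}}_I\le C_*\sum_j\tn{\mathbf 1_{\mathcal K^c}\,\Theta^{-1}\T G_{I,j}}_I+C_R .$$
\end{lemma}

\begin{proof}
Let $\phi$ be $\phi_I$ times a cut-off which vanishes on $\mathcal K$. On its support, $|H|_*+s|\nabla H|_*$ is small, so that $X$ is future timelike for $g$. Denote by $\jp{\cdot,\cdot}_*$ the inner product associated with $|\cdot|_*$, and put
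$$J^\alpha=s^2\varpi_I\Big(g^{\alpha\beta}\jp{\nabla_\beta\phi,\nabla_X\phi}_*-\tfrac12X^\alpha g^{\mu\nu}\jp{\nabla_\mu\phi,\nabla_\nu\phi}_*\Big).$$
By Lemma \ref{frame}(1), and with absolute constants,
\begin{align*}
\partial_\alpha J^\alpha&=s^2\varpi_I\big(\jp{\widetilde\Box_g\phi,\nabla_X\phi}_*+\Lambda\mathcal Q+O(|\nabla\phi|_*^2)\big),\\
\partial_\alpha\big(\varpi_I|\phi|_*^2X^\alpha\big)&=\varpi_I\big(-4\Lambda|\phi|_*^2+2\jp{\phi,\nabla_X\phi}_*+O(|\phi|_*^2)\big).
\end{align*}
The quadratic form $\mathcal Q$ equals $2|\nabla\phi|_*^2$ when $g=\eta$, and hence $\mathcal Q\ge|\nabla\phi|_*^2$. The top of $\Omega_{t_*}$ is spacelike. The outgoing flux through it is nonpositive for $J$ and nonnegative for the second current. Integration and the Cauchy-Schwarz inequality give the first estimate.

For the second, we integrate $\T(\varpi_I\rho^2\jp{x_0}^dG_{I,j}^2)$ with respect to $\dr p\,\dr x\,\dr t$. We have $\T x_0=0$. By \eqref{Ttau}, outside $\mathcal K$ we also have $-\T(\varpi_I\rho^2)\ge c\Lambda\Theta\varpi_I\rho^2$, with an absolute constant $c>0$. The flux through the top again has the favourable sign.
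\end{proof}

\subsection{The commuted equations}

\begin{lemma}\label{errors}
There are integers $l_*$ and $l$, with $l_*$ independent of $N$, such that for $|I|\le2N-2$ and outside $\mathcal K$,
\begin{align}
s^2|\widetilde\Box_g\phi_I|_*&\le C_*\sum_j\mathcal AG_{I,j}+C\sum_{|J|<|I|}\sum_j\mathcal AG_{J,j}+C\rho^{-\gamma/2}\sum_{|J|\le|I|}U_J+C\rho^3,\label{errW}\\
|\T G_{I,j}|&\le C_*\|\mathring f_j\|_{l_*}\mathcal BU_I+C\|\mathring f_j\|_l\,\rho^{2\delta N}\sum_{|J|<|I|}\mathcal BU_J+C\rho^{-\delta}\Theta\sum_{|J|\le|I|}\rho^{a_I-a_J}|G_{J,j}| .\label{errV}
\end{align}
\end{lemma}

\begin{proof}
On the support of $f_j$, Lemma \ref{char} gives
$$E\sim1,\qquad|w|_*+|p|_*\le C_*\kappa\jp{x_0},\qquad m_j^2\le C_*q\le C_*\kappa^2\jp{x_0}.$$
Put $V_i=\sum_{|J|\le i}|\Lie^Jh|_*$, so that $V_N\lesssim\rho^{-\gamma/2}$. By Lemma \ref{frame}(2),
\begin{equation}\label{lastZ}
|\Lie_Z\phi_I|_*\le C_*\kappa^{-1}U_I,\qquad|\partial_\alpha\phi_I|_*\le C_*\jp u^{-1}U_I,\qquad V_i\lesssim\kappa^{-1}\sum_{|J|<i}U_J\quad(i\ge1).
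\end{equation}
In each product below, at most one factor carries more than $N$ derivatives of $h$.

\emph{Step 1: derivatives of the Hamiltonian.} Let $i\le2N-1$. The $\Zh$-derivatives of order $i$ of the functions $A$, $B$, $C$ in \eqref{ham} are bounded respectively by
$$\kappa^2\jp{x_0}^2V_i,\qquad\jp{x_0}V_i,\qquad\kappa^{-2}V_i .$$
For $i\le N$ they are also bounded by a constant. The function $C$ enters \eqref{ham} only through $AC$, whose derivatives of order $i$ are thus bounded by $\jp{x_0}^2V_i$. It follows that
\begin{equation}\label{Hhigh}
|\Zh^J\Hh|\lesssim\kappa^2\jp{x_0}^4V_{|J|}.
\end{equation}
By the mass shell relation, a variation $\dot H$ of $H$ changes $\Hh$ by $\dot H(p,p)/2p^0$. Separating the term in which all derivatives fall on one factor $h$, we get
\begin{equation}\label{Hprinc}
\Big|\Zh\Zh^I\Hh+\frac{(\Lie_Z\phi_I)(g^{-1}p,g^{-1}p)}{2p^0}\Big|\lesssim\kappa^2\jp{x_0}^4V_{|I|}.
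\end{equation}

\emph{Step 2: the Vlasov equation.} The case $|I|=0$ is trivial. Otherwise we use Lemma \ref{comm}, and consider first $\{\Zh^I\Hh,f_j\}$. Lemma \ref{fpoint}, applied under \eqref{BAstar}, gives
$$|\partial f_j|+\jp u^{-1}|\Zh f_j|\le C_*\|\mathring f_j\|_{l_*}\jp{x_0}^{-d-4}.$$
Combining this with \eqref{bracket}, \eqref{Hprinc} and \eqref{lastZ}, we bound the bracket by the first two terms of \eqref{errV}.

Now consider a term $\Zh^J\Hh\,\Zh^Kf_j$ which satisfies \eqref{indices}. If $|J|\le N$, we use \eqref{hier} with $\lambda=\rho^{2\delta}$ and obtain the third term of \eqref{errV}. If $|J|>N$, then $|K|\le N-1$, and Lemma \ref{fpoint} gives
\begin{equation}\label{flow}
|\Zh^Kf_j|\lesssim\|\mathring f_j\|_l\,\rho^{2\delta N}\jp{x_0}^{-d-6}.
\end{equation}
By \eqref{Hhigh} and \eqref{lastZ}, this contributes to the second term.

\emph{Step 3: the wave equation.} We apply $\Lie^I$ to \eqref{reduced}, using $\Lie_Z+2$ in place of $\Lie_Z$ when $Z=S$. Lie derivatives commute with $\nabla$ and with contractions. The commutator is a sum of terms $(\Lie^JH)^{\alpha\beta}\nabla_\alpha\nabla_\beta\phi_K$ with $|K|<|I|$ and $|J|+|K|\le|I|$. By Lemma \ref{frame}(c\hspace{0pt}f.\ part (3)),
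$$s^2|\nabla^2\phi_K|_*\lesssim\sum_{|K'|\le|K|+1}U_{K'}\lesssim V_{|K|+2}.$$
In these terms and in those of $\Lie^IQ$, at least two factors vanish with $h$, and all but one of them are bounded pointwise by $V_N$. So they give the third term of \eqref{errW}. The gauge source has bounded Cartesian components, and it contributes at most $Cs^2\kappa^{-2}\le C\rho^3$.

For the matter term we integrate the vertical parts of the $\Zh$ by parts. We obtain $\int G_{I,j}\Pi_j\,\dr p$, with $|\Pi_j|_*\le C_*\kappa^2\jp{x_0}^2$, which gives the first term of \eqref{errW}. The other terms have the form
$$\int c(p)\,G_{K,j}\,\Lie_{\Zh}^J\Pi_j\,\dr p,\qquad|K|<|I|,\quad|J|+|K|\le|I| .$$
If $|J|\le N$, then $|\Lie^J_{\Zh}\Pi_j|_*\lesssim\kappa^2\jp{x_0}^2$ by Lemma \ref{symbol}, and we get the second term. If $|J|>N$, then Step 1 gives $|\Lie^J_{\Zh}\Pi_j|_*\lesssim\kappa^2\jp{x_0}^6(1+V_{|J|})$. By \eqref{flow} and \eqref{volume}, the contribution to \eqref{errW} is then at most $C\rho^{-1+2\delta N}(1+V_{|I|})$.
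\end{proof}

\subsection{Proof of Proposition \ref{top}}
Let
$$\mathcal E=\sum_{|I|\le2N-2}\Big(\|U_I\|_I+\sum_j\tn{G_{I,j}}_I\Big),$$
which is finite. We insert Lemma \ref{errors} into Lemma \ref{energy} and use Lemma \ref{coupling}. The first terms of \eqref{errW} and \eqref{errV} couple only quantities with the same multi-index, so their sum is at most $C_*\mathcal E$. The term $\rho^3$ has bounded norm. By \eqref{aI}, each of the other terms gains a factor $\rho^{-\delta}\le R^{-\delta}$. Thus
$$\Lambda\mathcal E\le C_*\mathcal E+CR^{-\delta}\mathcal E+C_R .$$
We take $\Lambda\geq C_*+2$, and then $R$ so large that $CR^{-\delta}\le1$. This gives $\mathcal E\le C_R$.

Finally, $\varpi_I\gtrsim\rho^{-2\Lambda-14}$, and the Cartesian components of $\phi_I$ are bounded by $\rho|\phi_I|_*$. The Sobolev inequality on the unit cells gives the proposition.\qed

\section{Improvement of the bootstrap assumption}\label{close}

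\begin{prop}\label{improve}
Under the bootstrap assumption,
$$\psi=O^+_{N+3}\big(\rho^{-1}\jp{u_-}^{-\gamma}\big),\qquad\psi_{\LT}=O^+_{N+2}\big(\rho^{-1-\gamma}\jp{u_+}^\gamma\big).$$
\end{prop}

\begin{proof}
We interpolate between \eqref{BA} and Proposition \ref{top}, applying \eqref{interp} to $h$ and to $h_{\LT}$. Both weights in \eqref{BA} are at least $\rho^{-2}$. By the choice of $N$, we obtain $(\mathrm S_{N+5,\gamma/4})$. In particular $\psi=O_{N+5}(\rho^{-1+\gamma/4})$, and Proposition \ref{Tdecay} bounds $\Ric(g)$ to order $N+3$.

Now subtract the identities \eqref{ricci} for $g$ and $\hat g$. The gauge terms cancel, and $\mathcal N(\hat h)=O_\infty^+(\rho^{-2}\jp u^{-2})$. By \eqref{ref} and Lemma \ref{null},
\begin{equation}\label{boxpsi}
\Box\psi=P\,\dr u\otimes\dr u+O^+_{N+3}\big(\rho^{-2}\jp u^{-1}\jp{u_-}^{-\gamma}\big),
\end{equation}
where the first term is absent outside $\mathcal W$.

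We next estimate $P$. Let $\vartheta$ be $Z^I$ applied to $\psi_{AB}$ or $\psi_{L\Lb}$, with $|I|\le N+3$. These components of $\dr u\otimes\dr u$ vanish. Commuting $\Box$ with the frame produces only terms $r^{-2}\Omega_{ij}\psi$ and $r^{-2}\psi$. Since $L\Lb(r\vartheta)=-r\Box\vartheta+r^{-1}\Delta_\omega\vartheta$, we obtain in $\mathcal W$, for every $\epsilon>0$,
$$|L\Lb(r\vartheta)|\lesssim\rho^{-1+\epsilon}\jp u^{-1}+\rho^{-2+\gamma/4}.$$
We integrate along $L$, starting from $\{t=0\}$ or from the boundary of $\mathcal W$. At the starting point, $\rho\sim\jp u$ and $|\Lb(r\vartheta)|\lesssim\jp u^{-1+\gamma/4}$. With \eqref{gain} for the remaining derivatives, this gives
$$\partial(\psi_{AB}),\ \partial(\psi_{L\Lb})=O^+_{N+3}\big(\rho^{-1}\jp u^{-1+\gamma/4}\big).$$
The same holds for $\hat h$, and hence for $h$. Therefore $P=O^+_{N+3}(\rho^{-2}\jp u^{-2+\gamma/2})$.

Since $\frac32\gamma<1$, the first term of \eqref{boxpsi} can now be absorbed into the second. Lemma \ref{wave} and \eqref{psidata} give the bound for $\psi$. By the gauge condition, $\Gamma^{\rm lin}(\psi)$ consists of terms which are at least quadratic in $h$ or in $\hat h$. It is therefore $O^+_{N+2}(\rho^{-2}\jp u^{-1})$, and Lemma \ref{gauge} gives the bound for $\psi_{\LT}$.
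\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{main}]
By Proposition \ref{improve} and \eqref{ref}, the metric $g_n$ satisfies $(\mathrm S_{N,\delta/2})$ on $\Omega_{t_*}$ for all $t_*<t_n$. The constant is independent of $n$ and $t_*$. Hence $(\mathrm S_{N,\delta})$ holds with constant $K/2$ outside a fixed compact set. By \eqref{cauchy}, it holds with the same constant on that set when $n$ is large. If $t_n$ were finite, the local theory would extend the solution, and \eqref{BA}, beyond $t_n$. So $t_n=\infty$ for all large $n$.

These global solutions satisfy $(\mathrm S_{N+2,\delta'})$ for every $\delta'>0$, uniformly in $n$. By \eqref{cauchy}, they are also bounded in $C^\infty$ on every compact set. We may therefore repeat Propositions \ref{top} and \ref{improve} with $N+2$ in place of $N$ and with the same $\Lambda$. By induction, the bounds of Proposition \ref{improve} hold to all orders.

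Since $h^1_n=h^1_\infty+\psi_n$, this proves the bounds for the metric in \eqref{sharp}, and these imply \eqref{weak}. The bound for $T$ is Proposition \ref{Tdecay}. The last assertion of the theorem follows from these uniform bounds and \eqref{cauchy}.
\end{proof}

\section{Applications}\label{appl}

\subsection{Proof of Corollary \ref{small}}
If the corollary were false, there would be a sequence of non-dispersing data which tends to the trivial data in every seminorm. The normalized masses lie in $[0,4]$, so they converge along a subsequence. Minkowski space disperses, and this contradicts Theorem \ref{main}.\qed

\subsection{Proof of Corollary \ref{large}}
The existence of an anti-trapped surface is an open condition. By Theorem \ref{main}, it only remains to give examples. We first construct a spherically symmetric massless solution which is close to an outgoing Vaidya spacetime. In Bondi coordinates, let
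$$g=-e^{2\beta}\Big(1-\frac{2\mathfrak m}r\Big)\dr u^2-2e^\beta\,\dr u\,\dr r+r^2\dr\omega^2 .$$
We describe an outgoing particle by $z=p^r>0$ and by its angular momentum $\ell$. Put
$$\Delta=\Big(z^2+\Big(1-\frac{2\mathfrak m}r\Big)\frac{\ell^2}{r^2}\Big)^{1/2},\qquad Y=e^\beta p^u=\frac{\ell^2}{r^2(z+\Delta)},\qquad\dr\nu=\frac{\pi f}{2\Delta}\,\dr z\,\dr(\ell^2).$$
The equations for the components $G_{rr}$ and $G^u{}_u$ of the Einstein tensor, and the characteristic equations, are
\begin{equation}\label{bondi}
\begin{gathered}
\partial_r\beta=\frac1r\int Y^2\,\dr\nu,\qquad\partial_r\mathfrak m=\int Y\Delta\,\dr\nu,\qquad\frac{\dr u}{\dr r}=\frac{e^{-\beta}Y}z,\\
z\frac{\dr z}{\dr r}=\frac{\ell^2}{r^3}\Big(1-\frac{3\mathfrak m}r\Big)-\frac1r\int(Yz'-Y'z)^2\,\dr\nu' .
\end{gathered}
\end{equation}
The last equation comes from the Hessian of $r$. On the quotient by the rotations, this Hessian is $\mathfrak mr^{-2}g_{ab}-\frac r2(G_{ab}-g_{ab}G^c{}_c)$, and we have replaced $G$ by $T$.

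We substitute $\ell^2=\varepsilon l$, $f=\varepsilon^{-1}\tilde f$ and $\zeta=1/r$. Then \eqref{bondi} becomes an evolution system in $\zeta$ for $(\tilde f,\mathfrak m,\beta)$. It consists of two ordinary differential equations and a scalar transport equation. The coefficients are smooth up to $\zeta=0$, contain no derivative of the unknowns, and carry a factor $\varepsilon$.

At $\zeta=0$ we prescribe $\beta=0$ and a smooth function $\tilde f\ge0$ with compact support in $\{-3<u<-2,\ z>0,\ l>0\}$. We define $\mathfrak m$ there by
$$\partial_u\mathfrak m=-\int z^2\,\dr\nu,\qquad\mathfrak m=0\ \text{ for }u\ge-2 .$$
We choose $\tilde f$ so that $M=\mathfrak m(-3)>2$. The usual Sobolev estimates give a smooth solution on an interval of $\zeta$ of length at least $c/\varepsilon$. For small $\varepsilon$ it exists for $r\ge\frac12$, and the matter stays in $-4<u<-1$.

We check the remaining Einstein equations. By the first two equations of \eqref{bondi}, $G-T=\alpha\,\dr u^2+\alpha'\dr\omega^2$. The characteristics in \eqref{bondi} differ from the geodesics only by a term proportional to $\alpha$, so the divergence of $T$ is a multiple of $\alpha$. The radial component of the Bianchi identity then expresses $\alpha'$ as a multiple of $\alpha$. The other component gives a linear homogeneous equation in $\zeta$ for $r^2e^{-\beta}\alpha$, with bounded coefficients. This quantity vanishes at $\zeta=0$ by the choice of $\mathfrak m$. Hence $\alpha=\alpha'=0$, and we have a solution of \eqref{EV}.

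Now set $t=u+r$. The solution is flat for $u\ge-1$, so it is smooth on all of $\M$. For $u\le-4$ it equals $\eta+Mb^{KS}$. With this tail, $h^1$ vanishes for $u\le-4$, is $O_\infty(\rho^{-1})$, and satisfies $h^1_{\LT}=0$. For small $\varepsilon$,
$$g^{-1}(\dr t,\dr t)=1-\frac{2\mathfrak m}r-2e^{-\beta}<0 .$$
Thus the data induced on $\{t=0\}$ disperse. The spheres $4<r<2M$ of the initial slice lie in the white hole region of the Schwarzschild metric, and they are anti-trapped.

To obtain massive examples, we keep $\mathring f$ and give the particles a small mass $m$. Spherically symmetric data are determined by the Hawking mass $\mathfrak m(r)$ and by the normal derivative of $r$. The momentum constraint gives the radial component of $\mathring k$, and the other constraint is an ordinary differential equation for $\mathfrak m$. We prescribe the normal derivative of $r$ to be its Kerr-Schild value $\frac{2\mathfrak m}r(1+\frac{2\mathfrak m}r)^{-1/2}$, plus the same compactly supported correction as in the massless data. The resulting data are Kerr-Schild outside the matter, and they converge to the massless data as $m\to0$. By Theorem \ref{main}, they disperse for small $m$.

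In either case we may finally add to $\mathring f$ a small function without symmetry, supported where $\mathring f>0$, whose energy and momentum densities vanish. This preserves the constraints, and Theorem \ref{main} applies once more.\qed

\end{document}
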